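\documentclass[abstract]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\der}[2]{\frac{\partial {#1}}{\partial {#2}}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title{The contact camel theorem at fractional capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

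\begin{document}

\maketitle

\begin{abstract}
\noindent
We study when a prequantized ball in $\R^{2n}\times S^1$ can be moved by a contact isotopy through a smaller hole in a wall. This is known to be impossible if an integer separates the capacities of the ball and the hole. First we use a cyclic version of the discrete Herglotz variational principle to show that fractions with denominator less than $n$ are obstructions too, with finitely many exceptions. Then we construct isotopies that take every ball whose capacity is not such a fraction through a smaller hole. Outside a finite set of capacities, which is empty for $n\leq 5$, the contact camel theorem therefore holds for the ball of capacity $R\geq 1$ if and only if $R$ is rational with denominator less than $n$.
\end{abstract}

\section{Introduction}

Two of the best known results of symplectic topology concern the motion of a round ball. By the non-squeezing theorem \cite{Gromov} it does not fit into a thinner cylinder, and by the camel theorem \cite{EG,Viterbo} it cannot be moved through a smaller hole in a wall. Contact transformations may contract phase space, as damped mechanical systems do, so neither statement holds in standard contact $\R^{2n+1}$. Part of the rigidity returns when the last coordinate is made periodic.

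To be precise, let $n\geq 2$ and consider the manifold $M=\R^{2n}\times S^1$, where $S^1=\R/\Z$, with coordinates $(x,p,z)$ and contact form
\[ \eta=\d z-p\,\d x . \]
Products of two vectors are scalar products. We identify $w=(x,p)$ with $x+ip\in\CC^n$ and split off the last degree of freedom by writing $w=(w',w'')$, with $w''=(x'',p'')\in\R^2$. All balls are closed, and the \emph{capacity} of a ball is $\pi$ times the square of its radius. The wall with a hole of capacity $r$ is
\[ P_r=\{w\in\R^{2n} : x''=0,\ \pi|w|^2\geq r\}. \]
We say that the ball of capacity $R$ \emph{passes through} this hole if there are a ball $B\subset\{x''<0\}$ of capacity $R$ and a compactly supported contact isotopy $\psi_t$ of $M$, $t\in[0,1]$, such that $\psi_0$ is the identity and
\begin{equation}\label{passing}
\psi_t(B\times S^1)\cap(P_r\times S^1)=\emptyset \quad\text{for all } t,
\qquad \psi_1(B\times S^1)\subset\{x''>0\}.
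\end{equation}
Let $\rho_n(R)$ be the infimum of all $r$ for which this is possible. Translations show that $\rho_n(R)\leq R$. The contact camel theorem for the ball of capacity $R$ is the statement that $\rho_n(R)=R$.

Eliashberg, Kim and Polterovich \cite{EKP} found that rigidity in $M$ depends on the scale. A prequantized ball $B\times S^1$ of capacity less than $1$ can be squeezed into an arbitrarily small one, so $\rho_n(R)=0$ for $R<1$. On the other hand, one prequantized ball cannot be squeezed into a smaller one if an integer separates their capacities (see also \cite{Sandon}). Chiu \cite{Chiu} and Fraser \cite{Fraser} showed that the integer is not needed when both capacities are at least $1$, and a proof by generating functions was given in \cite{FSZ}.

For the camel problem, Allais \cite{Allais} proved that the ball does not pass through the hole if $r<k<R$ for some positive integer $k$. This gives $\rho_n(R)\geq\lfloor R\rfloor$. To our knowledge no better bound is available, and it has remained open whether the integer can be removed here too.

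In this paper we show that it cannot, in any dimension, but that for $n\geq3$ the integers are not the only obstructions. We prove that
\begin{itemize}
\item $\rho_n(k/l)=k/l$ for every fraction in lowest terms such that $2\leq l<n$ and $k$ does not divide $(l-1)!$ (Theorem \ref{thm-camel}),
\item $\rho_n(R)<R$ if none of $R,2R,\ldots,(n-1)R$ is an integer (Theorem \ref{thm-passing}).
\end{itemize}
For example, in $\R^6\times S^1$ the camel theorem holds exactly for the capacities $1,\frac32,2,\frac52,\ldots$. The divisibility condition excludes finitely many capacities $R\geq 1$ in each dimension, and none for $n\leq5$. It cannot be dropped, since $\rho_n(6/5)<6/5$ for all $n$. We do not decide the other excluded capacities, and we do not compute $\rho_n(R)$ where it is smaller than $R$.

Our main tool comes from numerical analysis. Vermeeren, Bravetti and Seri \cite{VBS} construct contact integrators by discretizing Herglotz' variational principle \cite{Herglotz}, so that the action is produced by a recursion in the coordinate $z$. We apply this idea to closed discrete curves. Because the recursion is monotone in $z$, it defines an action with a cyclic symmetry on a finite-dimensional space. The integrator only has to be consistent with the contact flow, so no existence or uniqueness theory for generating functions is needed.

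Several other ingredients have earlier sources. Finite-dimensional discretizations of the symplectic action go back to Chaperon \cite{Chaperon}, and our estimates on spaces of Fourier modes follow Ekeland and Hofer \cite{EH}. Cyclic symmetry was brought to contact non-squeezing in \cite{Chiu,Fraser}, and our action plays the role of the invariant function that detects translated chains in \cite{FSZ}. For prime $k$, the capacities of Zhang \cite{Zhang} obstruct squeezing a ball into $\{\pi|w'|^2<r\}$ at the same fractions $k/l$. This does not give a camel theorem, because a ball passing through the hole need not lie in that set at any time.

The paper is organized in the following way. In section \ref{sec:hvp} we recall the continuous variational principle and the closed orbits that matter to us. In section \ref{sec:dhvp} we define the cyclic discrete action, and in section \ref{sec:deform} we show that its level sets can be carried along a contact isotopy. Section \ref{sec:degree} contains the degree argument from which we derive the camel theorem in section \ref{sec:camel}. Finally, in section \ref{sec:passing} we construct the isotopies through smaller holes.

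\section{Herglotz' variational principle and closed orbits}\label{sec:hvp}

Let $F:M\to\R$ be smooth and compactly supported. We also regard it as a function on $\R^{2n+1}$ that is $1$-periodic in $z$. In its phase space form, Herglotz' principle defines the action of a curve $(x,p)$ by the differential equation
\begin{equation}\label{z-differential}
\dot z=p\,\dot x+F(x,p,z).
\end{equation}
The critical curves are the integral curves of the vector field $X_F$ given by
\begin{equation}\label{flow}
\begin{dcases}
\dot x=-F_p\\
\dot p=F_x+pF_z\\
\dot z=F-pF_p ,
\end{dcases}
\end{equation}
where the subscripts denote partial derivatives. This is the unique contact vector field with $\eta(X_F)=F$. (The contact Hamiltonian in the convention of \cite{VBS} is $-F$.)

\begin{definition}
Let $k$ be a positive integer. A \emph{$k$-orbit} of $F$ is a solution $(w,z):[0,1]\to\R^{2n+1}$ of Equation \eqref{flow} with $w(1)=w(0)$ and $z(1)=z(0)+k$.
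\end{definition}

\begin{proposition}\label{prop-conjugation}
Let $\psi_t$ be a contact isotopy of $M$ starting at the identity and let $F_t=\eta\big((\psi_t)_*X_F\big)$. Then $\supp F_t=\psi_t(\supp F)$. If $F$ has no $k$-orbit, then neither has $F_t$.
\end{proposition}
\begin{proof}
The function $F_t\circ\psi_t$ is the product of $F$ and the conformal factor of $\psi_t$, which gives the first claim. Since $(\psi_t)_*X_F$ is a contact vector field, it equals $X_{F_t}$. A $k$-orbit is the same as a $1$-periodic orbit in $M$ that winds $k$ times around $S^1$, and $\psi_t$ preserves winding numbers because it is isotopic to the identity.
\end{proof}

\begin{example}\label{ex-oscillator}
Let $f:[0,\infty)\to\R$ be smooth and compactly supported, and consider the nonlinear oscillator $F=f(\pi|w-c|^2)$ centred at $c\in\R^{2n}$. The quantity $s=\pi|w-c|^2$ is conserved and $\dot w=2\pi i f'(s)(w-c)$. Hence $w(1)=w(0)$ if and only if $s=0$ or $f'(s)$ is an integer. By Equation \eqref{z-differential}, the corresponding values of $z(1)-z(0)$ form the set
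\[ \spec(f)=\{f(0)\}\cup\{ms+f(s) : m\in\Z,\ s>0,\ f'(s)=-m\}. \]
It has measure zero, by Sard's theorem applied to the functions $s\mapsto ms+f(s)$. Replacing $f(s)$ by $\kappa f(s/\kappa)$ multiplies $\spec(f)$ by $\kappa$. Therefore we can achieve $k\notin\spec(f)$, so that $F$ has no $k$-orbit, by a rescaling with $\kappa>1$ arbitrarily close to $1$.
\end{example}

\section{Cyclic discrete Herglotz principle}\label{sec:dhvp}

Fix a positive integer $k$ and a smooth family of functions $F_t$, $t\in[0,1]$, supported in a common compact subset of $M$. Let $N$ be a multiple of $k$, so large that the step size $h=1/N$ satisfies $h\,|\partial_zF_t|\leq\frac12$ everywhere. Let $E$ be the space of $N$-periodic sequences $w_j=(x_j,p_j)$ in $\R^{2n}$. Sums over $j$ run over one period, and we set
\[ \|w\|^2=h\sum_j|w_j|^2 \qquad\text{and}\qquad Q(w)=\sum_jp_j(x_{j+1}-x_j). \]
The group $\Z_k$ acts on $E$, with the generator shifting the index by $N/k$.

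Following \cite{VBS}, we discretize Equation \eqref{z-differential} as
\begin{equation}\label{z-difference}
z_{j+1}-z_j=p_j(x_{j+1}-x_j)+hF_t(w_j,z_j).
\end{equation}
The value $z_N$ obtained from this recursion depends on where the closed curve is cut open. To restore the symmetry, we add a constant to the Lagrangian and adjust it until $z$ gains exactly $k$ in one period.

\begin{definition}
The \emph{cyclic action} $\cA=\cA_t(w,\zeta)$ of $(w,\zeta)\in E\times\R$ is the number for which there exists a real sequence $(z_j)_{j\in\Z}$ with
\begin{equation}\label{z-cyclic}
\begin{dcases}
z_{j+1}-z_j=p_j(x_{j+1}-x_j)+hF_t(w_j,z_j)+h(k-\cA)\\
z_{j+N}=z_j+k\\
h\sum_j(z_j-jkh)=\zeta .
\end{dcases}
\end{equation}
\end{definition}

On the level set $\cA=k$ we recover Equation \eqref{z-difference}. In what follows we write
\[ b_j=1+h\,\partial_zF_t(w_j,z_j)\in\left[\tfrac12,\tfrac32\right]. \]

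\begin{proposition}\label{prop-action}
The system \eqref{z-cyclic} has a unique solution $(z,\cA)$, which depends smoothly on $(t,w,\zeta)$. The cyclic action is $\Z_k$-invariant in $w$ and $1$-periodic in $\zeta$, and
\begin{equation}\label{action-sum}
\cA_t(w,\zeta)=Q(w)+h\sum_jF_t(w_j,z_j).
\end{equation}
\end{proposition}
\begin{proof}
Fix $t$ and $w$. The first line of \eqref{z-cyclic} determines $z_1,\ldots,z_N$ from $z_0$ and $\cA$. Since $b_j>0$, we have $\partial z_N/\partial\cA\leq-h$. Hence for each $z_0$ there is exactly one $\cA$ with $z_N=z_0+k$, and the sequence then extends to a solution of the first two lines.

The derivatives $\delta_j=\d z_j/\d z_0$ along this family of solutions satisfy
\[ \delta_{j+1}=b_j\delta_j-h\frac{\d\cA}{\d z_0},\qquad \delta_0=\delta_N=1 . \]
They are all positive, by forward induction if $\d\cA/\d z_0\leq0$ and by backward induction otherwise. Adding $1$ to $z_0$ adds $1$ to every $z_j$ and does not change $\cA$. Therefore $z_0\mapsto\zeta$ is a diffeomorphism of $\R$. This proves existence, uniqueness and periodicity, and smoothness follows from the implicit function theorem.

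If $(w_j,z_j)$ solves \eqref{z-cyclic}, then so does $(w_{j+N/k},z_{j+N/k}-1)$, with the same $\zeta$ and $\cA$. This gives the invariance. Summing the first line over a period gives Equation \eqref{action-sum}.
\end{proof}

From now on we consider $\cA_t$ as a function on $E\times S^1$. In the next statement all derivatives of $F=F_t$ are evaluated at $(w_j,z_j)$.

\begin{theorem}\label{thm-dEL}
At every point $(t,w,\zeta)$ there are $N$-periodic weights $\mu_j$, bounded above and below by positive constants depending only on $N$, such that
\begin{equation}\label{gradient}
\begin{gathered}
\der{\cA}{p_j}=\mu_j(x_{j+1}-x_j+hF_p),\qquad
\der{\cA}{x_j}=\mu_{j-1}p_{j-1}-\mu_jp_j+h\mu_jF_x,\\
h\der{\cA}{\zeta}=\mu_jb_j-\mu_{j-1},\qquad
\der{\cA}{t}=h\sum_j\mu_j\der{F}{t}.
\end{gathered}
\end{equation}
In particular, a critical point of $\cA_t$ with critical value $k$ satisfies
\begin{equation}\label{dEL}
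\begin{dcases}
x_{j+1}-x_j=-hF_p\\
b_j(p_j-p_{j-1})=h(F_x+p_jF_z)\\
z_{j+1}-z_j=h(F-p_jF_p).
\end{dcases}
\end{equation}
\end{theorem}

Equation \eqref{dEL} is a contact variational integrator for \eqref{flow}. Indeed, it implies that $\d z_{j+1}-p_j\,\d x_{j+1}=b_j(\d z_j-p_{j-1}\,\d x_j)$, so $b_j$ is the conformal factor of one step, compare \cite[Theorem 2]{VBS}.

\begin{proof}[Proof of Theorem \ref{thm-dEL}]
For $\sigma\in\R$ define $\mu_0=1$ and $\mu_j=(\mu_{j-1}+h\sigma)/b_j$. Then $\mu_N$ is a strictly increasing affine function of $\sigma$, so there is a unique $\sigma$ with $\mu_N=1$. All $\mu_j$ are positive, by forward induction if $\sigma\geq0$ and by backward induction otherwise. Rescale $\mu$ and $\sigma$ so that $h\sum_j\mu_j=1$. The weights depend continuously on $(b_j)\in[\frac12,\frac32]^N$, which gives the bounds.

A variation of the first line of \eqref{z-cyclic} reads
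\[ \delta z_{j+1}-b_j\,\delta z_j+h\,\delta\cA
=\delta\big(p_j(x_{j+1}-x_j)\big)+h\left(F_x\,\delta x_j+F_p\,\delta p_j+\der{F}{t}\,\delta t\right). \]
We multiply by $\mu_j$ and sum over a period. Since $\delta z_j$ is periodic and $\mu_jb_j-\mu_{j-1}=h\sigma$, the left hand side becomes $\delta\cA-\sigma\,\delta\zeta$. This proves \eqref{gradient}.

At a critical point we have $\mu_{j-1}=\mu_jb_j$, hence $p_j=b_jp_{j-1}+hF_x$. This is equivalent to the second line of \eqref{dEL}. The first line is $\partial\cA/\partial p_j=0$, and the third follows from the first and Equation \eqref{z-difference}.
\end{proof}

\section{Consistency and deformation of level sets}\label{sec:deform}

The cyclic action will describe the moving ball. To describe the hole we need a second family of functions. Write $E=E'\oplus E''$, according to the splitting $w=(w',w'')$. Given a smooth, compactly supported function $g$ on $[0,\infty)$, we define for $w\in E'$ and $t\in[0,1]$
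\begin{equation}\label{hole-action}
\cB_t(w)=Q(w)+(1-t)\,h\sum_jg(\pi|w_j|^2)+t\,g(\pi\|w\|^2).
\end{equation}
These functions are $\Z_k$-invariant. They connect the cyclic action $\cB_0$ of an oscillator to a function $\cB_1$ that is easy to estimate.

\begin{proposition}\label{prop-regular}
Assume that none of the functions $F_t$ has a $k$-orbit and that $k\notin\spec(g)$. For every sufficiently large $N$ there is a $\delta>0$ such that, everywhere and for all $t\in[0,1]$,
\[ |\nabla\cA_t|+|\cA_t-k|\geq\delta \qquad\text{and}\qquad |\nabla\cB_t|+|\cB_t-k|\geq\delta . \]
\end{proposition}
\begin{proof}
Choose $S$ such that $F_t(w,z)=0$ for $\pi|w|^2\geq S$ and $g(s)=0$ for $s\geq S$. We call a discrete curve \emph{remote} if $\pi|w_j|^2>S$ for all $j$. Near a remote curve the functions $\cA_t$ and $\cB_t$ coincide with $Q$, whose only critical value is $0$.

First we show that for large $N$ the number $k$ is not a critical value of any $\cA_t$. Otherwise there are solutions $y_j=(w_j,z_j)$ of \eqref{dEL}, with $w\in E$ not remote and $z_N=z_0+k$, for a sequence $N\to\infty$. We may assume that $z_0\in[0,1]$ and that the parameters $t$ converge. The vector fields $X_{F_t}$ are uniformly bounded and uniformly Lipschitz on $\R^{2n+1}$, so Equation \eqref{dEL} gives first $y_{j+1}-y_j=\cO(h)$ and then
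\[ y_{j+1}-y_j=hX_{F_t}(y_j)+\cO(h^2). \]
By the Arzel\`a--Ascoli theorem, a subsequence of the piecewise linear interpolations converges to a $k$-orbit of one of the $F_t$. This is a contradiction.

Similarly, a critical point of $\cB_t$ satisfies
\[ x_{j+1}-x_j=-2\pi h\gamma_jp_j,\qquad p_j-p_{j-1}=2\pi h\gamma_jx_j, \]
where $\gamma_j=(1-t)g'(\pi|w_j|^2)+t\,g'(\pi\|w\|^2)$ is uniformly bounded. Hence $|w_{j+1}|\leq(1+\cO(h))|w_j|$. If the critical value is $k$, the curve is not remote, so it is bounded independently of $N$. If such curves existed for a sequence $N\to\infty$, a subsequence would converge to a $1$-periodic solution of
\[ \dot w=2\pi i\left((1-t)\,g'(\pi|w|^2)+t\,g'\Big(\pi\int_0^1|w|^2\Big)\right)w . \]
Along this solution $s=\pi|w|^2$ is constant, so $\dot w=2\pi ig'(s)w$. The critical values converge to $\oint p\,\d x+g(s)\in\spec(g)$, which is again a contradiction.

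Now fix a large $N$ and suppose that there is no $\delta$ as claimed. Then there is a sequence of points and parameters along which the gradient tends to $0$ and the value tends to $k$. Only finitely many of these curves are remote, because the quadratic form $Q$ satisfies $|Q|\leq C|\nabla Q|^2$ for some constant $C$. So each of the others has a point in a fixed ball. In the case of $\cA_t$, Equation \eqref{gradient} shows that $x_{j+1}-x_j$ and $\mu_jp_j-\mu_{j-1}p_{j-1}$ are bounded. The same holds for $\cB_t$ with $\mu_j=1$, since $\cB_t-Q$ has bounded gradient. Going once around the curve, we see that the sequence is bounded. A limit point is a critical point with value $k$, which we have excluded.
\end{proof}

\begin{proposition}\label{prop-deformation}
In the situation of Proposition \ref{prop-regular}, there are a $\Z_k$-equivariant isotopy $\Theta_t$ of $E\times S^1$, starting at the identity, and a $\Z_k$-equivariant diffeomorphism $K$ of $E'$ such that
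\[ \cA_0>k\ \Longrightarrow\ \cA_t\circ\Theta_t>k
\qquad\text{and}\qquad
\cB_0>k\ \Longrightarrow\ \cB_1\circ K>k . \]
Both move points by a uniformly bounded distance.
\end{proposition}
\begin{proof}
Let $\chi$ be a smooth function supported in $(-\delta/2,\delta/2)$ and equal to $1$ near $0$. The time-dependent vector field
\[ -\chi(\cA_t-k)\,\der{\cA_t}{t}\,\frac{\nabla\cA_t}{|\nabla\cA_t|^2} \]
is smooth and invariant, and it is bounded by Proposition \ref{prop-regular} and Equation \eqref{gradient}. Let $\Theta_t$ be its flow. The derivative of $\cA_t$ along a trajectory vanishes whenever $\cA_t$ is close to $k$, so the sign of $\cA_t-k$ is preserved. The map $K$ is the time-one map of the same construction for $\cB_t$.
\end{proof}

\section{On equivariant degrees}\label{sec:degree}

The arithmetic in our result comes from the following statement of Borsuk--Ulam type. Its proof uses the classical method of comparing degrees of equivariant maps modulo the order of the group, see e.g.~\cite{IV}.

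Let $\CC_m$ denote $\CC$ with the generator of $\Z_k$ acting by $e^{2\pi im/k}$. Let $l$ be coprime to $k$, with $2\leq l\leq d$, and set
\[ V=(\CC_l)^d, \qquad W=\CC_1\oplus\cdots\oplus\CC_{l-1}. \]
Note that $\Z_k$ acts freely on $V\setminus\{0\}$. Let $U$ be any finite-dimensional orthogonal representation of $\Z_k$. The action on real parameters is trivial.

\begin{proposition}\label{prop-degree}
Consider continuous equivariant maps $\varphi$, $\Psi=(\Psi_1,\Psi_2)$ and $\omega$ of the variables $(t,a,u)\in[0,T]\times V\times U$, with values in $\R$, $\R\times U$ and $W$ respectively. Assume that
\begin{enumerate}
\item[(i)] $\Psi_1<0$ for $t=0$, $\Psi_1>0$ for $t=T$, and $\Psi_2-u$ is bounded,
\item[(ii)] $\varphi\geq1$ for all $t$, all $u$ and all $a$ outside a bounded set,
\item[(iii)] $\varphi<0$ at every zero of $\Psi$ whose stabilizer has more than $l$ elements.
\end{enumerate}
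If $\varphi$, $\Psi$ and $\omega$ have no common zero, then $k$ divides $(l-1)!$.
\end{proposition}
\begin{proof}
We write $|a|=\max_m|a_m|$ and restrict all maps to the box
\[ D=[0,T]\times\{|a|\leq L\}\times\{|u|\leq L\}, \]
where $L$ is so large that $|\Psi_2-u|<L$ everywhere and $\varphi>\frac12$ for $|a|=L$. These two inequalities, the signs in (i), condition (iii) and the absence of common zeros all survive small equivariant perturbations on $D$.

\emph{Step 1.} We may assume that $\Psi$ has finitely many zeros in $\{a=0\}$. Indeed, by approximating and averaging we can make $\Psi$ a polynomial. Let $\mathcal{P}$ be the space of equivariant polynomial self-maps of $\R\times U$ of degree less than $k$. If a point of $\R\times U$ has stabilizer $H$, then evaluation at this point maps $\mathcal{P}$ onto the fixed space of $H$, as one sees by interpolating on the orbit and averaging. The points with stabilizer $H$ form an open subset of this fixed space. By parametric transversality, after adding a small generic element of $\mathcal{P}$ to $\Psi$, the zeros with $a=0$ and a given stabilizer are countable. A countable real algebraic set is finite.

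Adding a small constant to $\varphi$, we may also assume that $\varphi\neq0$ at these zeros. Hence there is an $\varepsilon\in(0,\frac12)$ such that the part of $D$ where $|\varphi|\leq\varepsilon$ contains no zero of $(\Psi,\omega)$, and no zero of $\Psi$ with $a=0$.

\emph{Step 2.} By (i), the restriction of $\Psi$ to $D\cap\{a=0\}$ is linearly homotopic to $(t-\frac T2,u)$ without zeros on the boundary, so it has degree $1$. Write $1=n_-+n_+$, where $n_-$ and $n_+$ are the sums of the local degrees at the zeros with $\varphi<0$ and $\varphi>0$. By (iii), a zero with $\varphi>0$ has a stabilizer of order $q\leq l$. Since $q$ divides $k$, which is coprime to $l\geq2$, we have $q<l$, so $q$ divides $(l-1)!$. The orbit of this zero consists of $k/q$ points with the same local degree. Therefore
\begin{equation}\label{nplus}
(l-1)!\,n_+\equiv0\pmod k .
\end{equation}

\emph{Step 3.} For $s\in[0,L]$ let $D_s$ be the slice of $D$ on which $a_l=s$ and $a_m=0$ for $m>l$. Here we use that $l\leq d$. The slices have the same dimension as $\R\times U\times W$. The zeros of $(\Psi,\omega)$ with $\varphi<0$ form a compact subset of the interior of $D$, on which $\varphi<-\varepsilon$. By homotopy invariance, the degree of $(\Psi,\omega)$ on $D_s\cap\{\varphi<-\varepsilon\}$ does not depend on $s$. For $s=L$ this set is empty, so the degree is $0$.

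\emph{Step 4.} Choose positive integers $e_m$ with $le_m\equiv m\pmod k$. The map
\[ \omega_0(a)=\big(a_1^{e_1},\ldots,a_{l-1}^{e_{l-1}}\big)\in W \]
is equivariant, and on $D_0$ it vanishes only for $a=0$. Hence $(\Psi,\omega_0)$ has degree $n_-e_1\cdots e_{l-1}$ on $D_0\cap\{\varphi<\varepsilon\}$. Let $\chi$ be a continuous function equal to $0$ on $(-\infty,-\varepsilon]$ and to $1$ on $[\varepsilon,\infty)$. The map
\[ \big(\Psi,\ (1-\chi(\varphi))\,\omega+\chi(\varphi)\,\omega_0\big) \]
has the same degree on this set, because the linear homotopy between the two has no zeros on the boundary. By Step 3, its zeros with $\varphi<-\varepsilon$ contribute $0$. By Step 1, the remaining zeros form a compact subset of $\{|\varphi|<\varepsilon,\ a\neq0\}$, where the action is free. A small equivariant perturbation makes them non-degenerate. They then come in orbits of $k$ points with equal signs, since each group element has the same determinant on the source and on the target. It follows that $k$ divides $n_-e_1\cdots e_{l-1}$.

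Multiplying by $l^{\,l-1}$ we find $(l-1)!\,n_-\equiv0\pmod k$. Adding Equation \eqref{nplus} completes the proof.
\end{proof}

\section{The camel theorem}\label{sec:camel}

\begin{theorem}\label{thm-camel}
Let $k$ and $l$ be coprime positive integers with $l<n$. Assume that $l=1$ or that $k$ does not divide $(l-1)!$. If
\[ r\leq\frac kl\leq R, \]
then the ball of capacity $R$ does not pass through the hole of capacity $r$.
\end{theorem}

The case $l=1$ is the theorem of Allais \cite{Allais}. We include it because it needs only a few extra lines.

Before giving the proof we diagonalize $Q$. For $0\leq m\leq N/2$, let $T_m$ be the space of real sequences $\re(\alpha e^{2\pi imj/N})$ with $\alpha\in\CC$. These spaces are mutually orthogonal, and $T_m\cong\CC_m$ as a representation of $\Z_k$ if $0<m<N/2$. On $T_m$ with $m\geq1$, the difference quotient $(x_{j+1}-x_j)/h$ acts as $2\pi\lambda_mJ$, where $J$ is an orthogonal map commuting with the shift and
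\[ \lambda_m=\frac N\pi\sin\frac{\pi m}N . \]
Let $E_0$ be the space of constant curves and $E_{\pm m}=\{(x,\pm Jx) : x\in (T_m)^n\}$. Then $E$ is the orthogonal sum of the invariant subspaces $E_m$, $|m|\leq N/2$, and
\begin{equation}\label{diagonal}
Q(w)=\pi\sum_m\lambda_m\|\Pi_mw\|^2 ,
\end{equation}
where $\Pi_m$ is the projection onto $E_m$. The numbers $\lambda_m$ increase with $m$, and $\lambda_l$ tends to $l$ from below as $N\to\infty$. We write $E_{\geq l}$, $\Pi_{\geq l}$, etc.\ for sums over the indicated range. We use the same notation for $E'$ and $E''$, and for $m\geq1$ we identify $E''_m$ with $T_m$ by means of the coordinate $x''$.

\begin{proof}[Proof of Theorem \ref{thm-camel}]
Suppose that $\psi_t$ and a ball $B$ with centre $c$ satisfy \eqref{passing}. By compactness we can slightly enlarge the ball and shrink the hole, so we may assume that there are numbers $r'$ and $R'$ with
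\[ r<r'<\frac kl<R'<R . \]
Choose a smooth function $f\geq0$ with compact support in $[0,R)$ such that $f(s)\geq l(R'-s)$ for all $s$. By Example \ref{ex-oscillator} we may assume that $k\notin\spec(f)$. Let $F_t$ be obtained from $F_0=f(\pi|w-c|^2)$ as in Proposition \ref{prop-conjugation}. Next choose a smooth function $g\geq0$ with compact support in $[0,r')$ such that $g\geq\max_{t}\max_M F_t$ on $[0,r]$ and $k\notin\spec(g)$. Fix a multiple $N>2l$ of $k$, so large that Proposition \ref{prop-deformation} applies and $\lambda_lR'>k$.

Since $f\geq0$ and $0<\lambda_l\leq l$, we have $f(s)\geq\lambda_l(R'-s)$. For $v\in E_{\geq l}$, Equations \eqref{action-sum} and \eqref{diagonal} therefore give
\begin{equation}\label{lower-bound}
\cA_0(c+v,0)\geq\pi\lambda_l\|v\|^2+\lambda_l\big(R'-\pi\|v\|^2\big)=\lambda_lR'>k .
\end{equation}
For $t\in[0,1]$ let $\theta_t(v)\in E$ be the first component of $\Theta_t(c+v,0)$. For $t\in[1,T]$ let $\theta_t(v)$ be the curve $\theta_1(v)$ translated by $t-1$ in the $x''$-direction. The difference $\theta_1(v)-v$ is bounded and $v$ has mean zero, so we can fix $T$ such that the $x''$-component of $\theta_T(v)$ has positive mean for all $v$. We denote by $\xi=\xi(t,v)$ the $x''$-component of $\theta_t(v)$, which is a periodic real sequence, and set
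\[ y=y(t,v)=K\big(\theta_t(v)'\big)\in E' . \]
Both are continuous and equivariant, and they differ from the corresponding components of $v$ by a bounded amount.

We claim that
\begin{equation}\label{wall}
\xi=0\quad\Longrightarrow\quad Q(y)+g(\pi\|y\|^2)>k .
\end{equation}
First let $t\leq1$ and $w=\theta_t(v)$. If $\xi=0$, then $Q(w)=Q(w')$ and all points $w_j$ lie in the hyperplane $x''=0$. The support of $F_t$ meets this hyperplane only over the hole, so $F_t(w_j,z)\leq g(\pi|w_j'|^2)$ for every $z$. By Equations \eqref{action-sum} and \eqref{lower-bound} and Proposition \ref{prop-deformation},
\[ k<\cA_t\big(\Theta_t(c+v,0)\big)\leq\cB_0(w'). \]
If $t>1$ and $\xi=0$, then $w=\theta_1(v)$ lies in the hyperplane $x''=1-t<0$, on which $F_1$ vanishes. Hence $k<Q(w')\leq\cB_0(w')$, and $w'=\theta_t(v)'$. In both cases Proposition \ref{prop-deformation} gives $\cB_1(y)>k$, which proves the claim.

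Let $\bar\xi$ be the mean of $\xi$. It is negative for $t=0$ and positive for $t=T$.

Suppose that $l=1$ and choose $v_0\in E_1'$ with $\pi\|v_0\|^2=r'$. The map $(\Pi_{\geq1}y,\Pi_{\geq1}\xi)-v_0$ differs from $v$ by a bounded amount, so together with $\bar\xi$ it has degree $1$ on a large box, and there is a common zero. At this zero $\xi=0$ and $y\in v_0+E'_{\leq0}$. Then $g(\pi\|y\|^2)=0$ and $Q(y)\leq r'<k$, contradicting \eqref{wall}.

Now let $l\geq2$. We split $E_{\geq l}=V\oplus U$ with
\[ V=E_l'\cong(\CC_l)^{n-1},\qquad U=E'_{>l}\oplus E''_{\geq l}, \]
identify $W$ with $T_1\oplus\cdots\oplus T_{l-1}$, and apply Proposition \ref{prop-degree} with $d=n-1$ to
\[ \varphi=\pi\|y\|^2-r',\qquad \Psi_1=\bar\xi,\qquad \Psi_2=(\Pi_{>l}\,y,\Pi_{\geq l}\,\xi),\qquad \omega=(\Pi_1\xi,\ldots,\Pi_{l-1}\xi). \]
Conditions (i) and (ii) hold by the signs of $\bar\xi$ and the boundedness noted above.

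To check (iii), consider a zero of $\Psi$ that is fixed by a subgroup of order $q>l$. This subgroup fixes $y$ and $\xi$, but it has no non-zero fixed vector in $T_m$ for $1\leq m\leq l$. Together with $\Psi=0$ this gives $\xi=0$ and $y\in E'_{\leq0}$. Hence $Q(y)\leq0$, and \eqref{wall} shows that $g(\pi\|y\|^2)>0$. It follows that $\varphi<0$.

Finally, at a common zero of $\varphi$, $\Psi$ and $\omega$ we would have $\xi=0$, $y\in E'_{\leq l}$ and $\pi\|y\|^2=r'$. Then
\[ Q(y)+g(\pi\|y\|^2)\leq\lambda_lr'\leq lr'<k, \]
which is impossible by \eqref{wall}. So Proposition \ref{prop-degree} shows that $k$ divides $(l-1)!$, contrary to our assumption.
\end{proof}

\section{Passing through smaller holes}\label{sec:passing}

We now show that the bound $l<n$ is optimal. The ball $\{\pi|w|^2\leq R\}$ touches the hypersurface $\{\pi|w'|^2=R\}$ only where $w''=0$, and we will detach it by a deformation whose effect is of second order. This is similar in spirit to the local squeezing constructions of Lalonde and McDuff \cite{LM}.

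It is convenient to work in the symplectization. For $q=(q_0,q',q_n)\in(\CC\setminus\{0\})\times\CC^{n-1}\times\CC$, with $q'=(q_1,\ldots,q_{n-1})$, define a point of $M$ by
\[ w=\frac{(q',q_n)}{\sqrt\pi\,|q_0|},\qquad z=\frac{\arg q_0}{2\pi}+\frac12xp . \]
The fibres of this map are the rays through the origin, and $\frac12\im(\bar q\,\d q)=\pi|q_0|^2\eta$. If a real function $G$ is positively homogeneous of degree $2$, then its Hamiltonian flow $\dot q=i\nabla G$ preserves this form and commutes with dilations, so it induces a contact flow on $M$. Set
\[ C=\frac12\big(|q'|^2-R|q_0|^2\big),\qquad A=C+\frac12|q_n|^2 . \]
The ball $\{\pi|w|^2\leq R\}$ corresponds to $\{A\leq0\}$, and the set $\{\pi|w'|^2<R\}$ to $\{C<0\}$.

\begin{definition}
A \emph{mode of frequency} $\nu\in\R$ is a smooth complex function $f(q_0,q')$ on $(\CC\setminus\{0\})\times\CC^{n-1}$, positively homogeneous of degree $1$, such that for all $s\in\R$
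\[ f(e^{-iRs}q_0,e^{is}q')=e^{i\nu s}f(q_0,q'). \]
\end{definition}

In other words, the derivative of $f$ along the Hamiltonian flow of $C$ is $i\nu f$.

\begin{proposition}\label{prop-modes}
Assume that there are finitely many modes $f_j$, with distinct frequencies $\nu_j\in(0,1)$, that have no common zero on $\{C=0\}$. Then $\rho_n(R)<R$.
\end{proposition}
\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the real scalar product on $\CC$ and set
\[ f=\sum_jf_j,\qquad \tilde f=\sum_j\nu_jf_j,\qquad \Delta=\sum_j\nu_j(1-\nu_j)|f_j|^2 . \]
The function $\Delta$ is non-negative, and it is positive on $\{C=0\}$. We have
\[ |\tilde f|^2-\langle f,\tilde f\rangle=-\Delta+\Omega,
\qquad\text{where}\quad
\Omega=\sum_{j\neq m}(\nu_j-1)\nu_m\re(f_j\bar f_m). \]
Consider the homogeneous Hamiltonians
\[ G_1=\langle q_n,-if\rangle,\qquad
G_2=\frac12\sum_{j\neq m}\frac{(\nu_j-1)\nu_m}{\nu_j-\nu_m}\im(f_j\bar f_m). \]
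Their derivatives along the flow of $C$ are $\langle q_n,\tilde f\rangle$ and $\frac12\Omega$. By antisymmetry of the Poisson bracket, the derivatives of $C$ along their flows are $-\langle q_n,\tilde f\rangle$ and $-\frac12\Omega$.

We apply the flow of $G_1$ for a short time $\varepsilon$ and then the flow of $G_2$ for time $\varepsilon^2$. By homogeneity it suffices to follow initial points in the compact set $\{|q_0|=1,\ A\leq0\}$. The estimates below are uniform on this set, and all functions are evaluated at the initial point.

Along the first flow the velocity of $q_n$ is $f$, and the velocity of $(q_0,q')$ is bounded by a multiple of the current value of $|q_n|$. After time $\tau\leq\varepsilon$, the pair $(q_0,q')$ has therefore moved by $\cO(\varepsilon(|q_n|+\varepsilon))$ and the last coordinate is $q_n+\tau f+\cO(\varepsilon^2(|q_n|+\varepsilon))$. Integrating the derivative of $C$, we find that its value at time $\varepsilon$ is
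\[ C-\varepsilon\langle q_n,\tilde f\rangle-\frac{\varepsilon^2}2\langle f,\tilde f\rangle
=A-\frac12|q_n+\varepsilon\tilde f|^2+\frac{\varepsilon^2}2(\Omega-\Delta), \]
up to an error $\cO(\varepsilon^2(|q_n|+\varepsilon)^2)$. The second flow adds $-\frac12\varepsilon^2\Omega$, up to an error of the same order. Since $(|q_n|+\varepsilon)^2=\cO(|q_n+\varepsilon\tilde f|^2+\varepsilon^2)$, the final value $C_\varepsilon$ of $C$ satisfies
\begin{equation}\label{second-order}
C_\varepsilon\leq A-\frac14|q_n+\varepsilon\tilde f|^2-\frac{\varepsilon^2}2\Delta+\cO(\varepsilon^4)
\end{equation}
for small $\varepsilon$. Suppose that $C_\varepsilon\geq0$ at some initial point, for a sequence $\varepsilon\to0$. The first three terms on the right hand side of \eqref{second-order} are non-positive, so $A$, $q_n$ and $\Delta$ tend to $0$ along these points. At a limit point we get $C=\Delta=0$, which is impossible. Hence, for small $\varepsilon$, we have a contact isotopy that takes the prequantized ball of capacity $R$ centred at the origin into $\{\pi|w'|^2<r\}$, for some $r<R$.

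Translations in $x''$ preserve $\eta$, so the same deformation can be applied to a ball centred far out on the negative $x''$-axis, without leaving $\{x''<0\}$. Next we apply the maps $(x'',p'')\mapsto(\kappa x'',p''/\kappa)$, which preserve $\eta$ and this half-space. We increase $\kappa$ from $1$ until $\pi(|w'|^2+|p''|^2)<r$ on the whole image. A translation in $x''$ then takes the image through the hole of capacity $r$. Cutting off the contact Hamiltonians outside the compact region swept out by the ball makes the isotopy compactly supported.
\end{proof}

\begin{theorem}\label{thm-passing}
If none of the numbers $R,2R,\ldots,(n-1)R$ is an integer, then the ball of capacity $R$ passes through a hole of capacity smaller than $R$.
\end{theorem}
\begin{proof}
For $j=1,\ldots,n-1$ let $m_j=\lfloor jR\rfloor$ and
\[ f_j=\bar q_0^{\,j}\,\bar q_j^{\,m_j}\,|q_0|^{1-j-m_j}. \]
This is a mode of frequency $jR-m_j$. By assumption these frequencies lie in $(0,1)$ and are distinct. On $\{C=0\}$ one of $q_1,\ldots,q_{n-1}$ is non-zero, so Proposition \ref{prop-modes} applies.
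\end{proof}

\begin{example}
The ball of capacity $\frac32$ passes through a smaller hole in $\R^4\times S^1$, but not in $\R^{2n}\times S^1$ for $n\geq3$. The ball of capacity $\frac43$ passes through a smaller hole for $n=2$ and $n=3$, but not for $n\geq4$. A ball of irrational capacity passes through a smaller hole in every dimension.
\end{example}

\begin{example}\label{ex-exception}
The divisibility condition in Theorem \ref{thm-camel} cannot be omitted. Let $R=\frac65$, and let $\Z_6$ act on the sphere $S=\{|q'|^2=R\}\subset(\CC_5)^{n-1}$, where the action is free, and on the unit sphere $S^3\subset\CC_2\oplus\CC_3$. Conner and Floyd \cite{CF} showed that there is an equivariant map $S^3\to S^3$ of degree $0$.

From this we build an equivariant map $S\to S^3$ by induction over the skeleta of an invariant cell decomposition. After composition with the map of degree $0$, a map defined on one skeleton is null-homotopic. It thus extends over one cell in each orbit of the next dimension, and then equivariantly. Approximating by polynomials and averaging, we obtain smooth equivariant maps $\phi_m:(\CC_5)^{n-1}\to\CC_m$, $m=2,3$, without common zeros on $S$. By equivariance, the formula
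\[ f_m(\tau e^{-iRs},q')=\tau\,e^{ims/5}\,\phi_m(e^{-is}q'/\tau),\qquad \tau>0, \]
is unchanged under $s\mapsto s+2\pi/R$. It defines modes of frequencies $\frac25$ and $\frac35$ without common zeros on $\{C=0\}$. Hence $\rho_n(\frac65)<\frac65$ for every $n\geq2$.
\end{example}

To combine the two halves of the paper, let $\cE_n$ be the set of fractions $k/l>1$ in lowest terms such that $l<n$ and $k$ divides $(l-1)!$. This set is finite. It is empty for $n\leq5$, and $\cE_6=\{\frac65,\frac85,\frac{12}5,\frac{24}5\}$.

\begin{theorem}\label{thm-main}
Let $n\geq2$ and $R\geq1$.
\begin{enumerate}
\item[(a)] If $R\notin\cE_n$, then $\rho_n(R)=R$ if and only if $R$ is rational with denominator less than $n$.
\item[(b)] If $R\geq(n-2)!$, then $\rho_n(R)>R-\frac1{n-1}$.
\item[(c)] For fixed $R$, the threshold $\rho_n(R)$ tends to $R$ as $n\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
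Part (a) follows from Theorems \ref{thm-camel} and \ref{thm-passing}. For (b), write $\lfloor(n-1)R\rfloor/(n-1)$ in lowest terms as $k/l$. Then $l<n$ and $k\geq l\,(n-2)!$, so either $l=1$ or $k>(l-1)!$, and Theorem \ref{thm-camel} gives $\rho_n(R)\geq k/l$. For (c) we may assume that $R>1$. If $k$ is a large prime and $l=\lceil k/R\rceil$, then $l<k$, so Theorem \ref{thm-camel} gives $\rho_n(R)\geq k/l$ for all $n>l$. These fractions tend to $R$.
\end{proof}

\section{Conclusions}

We have used a contact variational integrator as a tool in contact topology. The discrete Herglotz principle gives an action with a cyclic symmetry (Proposition \ref{prop-action}), whose critical points at level $k$ are closed numerical orbits (Theorem \ref{thm-dEL}). Consistency of the integrator and a degree argument then yield a camel theorem at fractional capacities (Theorem \ref{thm-camel}).

Theorem \ref{thm-passing} shows that no other denominators occur. In contrast to the non-squeezing theorem for balls \cite{Chiu,Fraser}, the camel theorem thus fails at arbitrarily large capacities in every dimension. By Theorem \ref{thm-main}, the symplectic threshold is recovered for all $R\geq1$ in the limit of large dimension.

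Two questions remain. One is the exact value of $\rho_n(R)$ between consecutive obstructions. The other concerns the finite set $\cE_n$, where Example \ref{ex-exception} suggests that the answer is governed by the existence of $\Z_k$-equivariant maps from the unit sphere of $(\CC_l)^{n-1}$ to that of $\CC_1\oplus\cdots\oplus\CC_{l-1}$.

\end{document}
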